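\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Minimum Bisection and the Reconstruction Threshold\\
in the Planted Partition Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The planted partition model is the standard test case for the minimum
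bisection problem, and the minimum bisection is the maximum likelihood
estimate of the planted partition. With edge probabilities $a/n$ inside
the two classes and $b/n$ between them, the partition can be partly
recovered exactly when $(a-b)^2>2(a+b)$. The algorithms that reach this
threshold do not compute a minimum bisection. We determine whether the
minimum bisection itself reaches it.

At every fixed average degree it does not. In a range of parameters
above the threshold, the minimum bisection, with ties broken by random
edge weights, is uncorrelated with the planted partition. The same is
true of maximum modularity and of every criterion that trades the size
of the cut against the sizes or the volumes of boundedly many classes.
This failure occurs for any number of planted classes.

When the degree diverges, the minimum bisection does reach the
threshold. For every $\eps>0$ and all large degrees, every minimum
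bisection is correlated with the planted partition once
$(a-b)^2\ge(2+\eps)(a+b)$. We deduce this from a short proof of
Toulouse's prediction for the susceptibility of the
Sherrington--Kirkpatrick model.
\end{abstract}

\section{Introduction}

\subsection{The minimum bisection problem}

A bisection of a graph divides its vertices into two halves. The most
direct way to look for two clusters is to find a bisection that cuts as
few edges as possible. This is hard in the worst case, and since the
1980s it has been studied on random graphs in which a good partition has
been planted~\cite{Bop,BCLS,DF}.

\begin{definition}[The planted partition model]
Let $k\ge2$, $d>0$ and $\theta\in(0,1)$, and put
$\kappa(i,j)=k1_{\{i=j\}}-1$. Give each of $n$ vertices an independent
uniform label $\tau_v\in[k]$. Given the labels, form $G$ by joining each
pair $u,v$ independently with probability
$\frac dn(1+\theta\kappa(\tau_u,\tau_v))$.
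\end{definition}

For $k=2$ we write the labels as $\pm1$. The edge probabilities are then
$a/n$ and $b/n$, where $a=d(1+\theta)$ and $b=d(1-\theta)$, and
$d\theta^2=(a-b)^2/2(a+b)$.

Call an observation $Y$ \emph{uninformative} if
$\P(\tau_u=\tau_v\mid Y)\to1/k$ in probability for two uniformly random
vertices $u,v$. Let $d_*=d_*(k,\theta)$ be the supremum of the $d$ for
which $G$ is uninformative. Deleting edges at random lowers $d$, so $G$
is uninformative for every $d<d_*$.

Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ} predicted that
$d_*=\theta^{-2}$ for $k=2$. Mossel, Neeman and Sly~\cite{MNS15} proved
the lower bound. The upper bound, with efficient algorithms, is
in~\cite{Mas,MNS18}. For general $k$ one has
$c(k)\le d_*\le\theta^{-2}$ with $c(k)>0$~\cite{AS,BMNN}. The upper
bound is sharp for $k=3$~\cite{MSS,OAI}, but not in general.

Much less is known about the minimum bisection. When the degree is
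bounded, it differs from the planted partition. Coja-Oghlan, Cooley,
Kang and Skubch~\cite{CCKS} found its size when $d\theta^2\ge C\log d$.
Dembo, Montanari and Sen~\cite{DMS} showed that at large degree its size
detects the planted partition once $(a-b)^2/(a+b)$ exceeds
$8\mathsf P_*^2\approx4.66$, where $\mathsf P_*$ is the Parisi constant.
Sen~\cite{Sen} expressed its size at large degree through a Gaussian
spin glass. These results leave the following question open.

\begin{question}\label{q:main}
Is the minimum bisection correlated with the planted partition whenever
$(a-b)^2>2(a+b)$?
\end{question}

There is a known degenerate exception; see~\cite{Abbe}. If $d<2\log2$,
the giant component fits into one half of a bisection, and no edge is
cut at all. This says nothing about larger degrees.

\subsection{Likelihood and modularity in statistics}

Among bisections, the likelihood is a decreasing function of the number
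of cut edges. Question~\ref{q:main} therefore asks whether maximum
likelihood succeeds whenever some method does. The question applies
equally to the modularity of Newman and Girvan~\cite{NG}, which is used
far more widely in practice and is closely related to a
likelihood~\cite{New}. Bickel and Chen~\cite{BC} proved that criteria of
this kind are consistent when the degrees grow faster than $\log n$ and
the signal is strong. Their analysis does not apply near the threshold.

\subsection{Ground states and insights from statistical physics}

A minimum bisection is a ground state of the Ising model on $G$,
conditioned to be balanced. Up to the treatment of the balance
constraint, the posterior law of $\tau$ is the same model at one
particular positive temperature. So Question~\ref{q:main} asks whether
correlation with $\tau$ survives cooling.

Physics offers arguments on both sides. Zero-temperature cavity
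computations~\cite{RL} and simulations~\cite{ZM} suggest that
optimization fits the noise. On the other hand, Toulouse~\cite{Tou}
predicted that in the Sherrington--Kirkpatrick (SK) model, the boundary
between the spin glass and the ferromagnet does not depend on the
temperature. On this basis Javanmard, Montanari and
Ricci-Tersenghi~\cite{JMR} predicted that maximum likelihood reaches the
threshold in the Gaussian analogue of the planted partition model. For
graphs, their prediction reads as follows.

\begin{conjecture}\label{conj:large}
If $d\to\infty$ and $d\theta^2$ stays above a constant larger than $1$,
then the minimum bisection is correlated with the planted partition.
\end{conjecture}

\section{Our results}

We answer Question~\ref{q:main} in the negative at every fixed degree,
and we prove Conjecture~\ref{conj:large}.

For a partition $\sigma$ of the vertices, let $\cut(\sigma)$ be the
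number of edges joining different classes. The \emph{volume} of a class
is the sum of its degrees.

\begin{definition}\label{def:criterion}
A \emph{cut criterion} is one of the following optimization problems.
\begin{enumerate}[(i)]
\item Minimize $\Psi(\cut(\sigma),z_1,\dots,z_L)$ over
$\sigma:V\to[L]$, where $L$ is fixed and $z_i$ is the size of class $i$.
The function $\Psi$ is nondecreasing in its first argument. It may
depend on $n$ and $|E|$, and it may take the value $+\infty$.
\item The same, with $z_i$ the volume of class $i$.
\item Maximize modularity over all partitions. Equivalently, minimize
$\cut(\sigma)+\sum_iz_i^2/(4|E|)$, where the $z_i$ are the volumes.
\end{enumerate}
To break ties, give the edges independent weights, uniform on $[0,1]$.
Among the optimizers, keep those with the fewest cut edges, and among
these, keep those whose cut has the least weight. Let $\hat\sigma$ be a
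uniformly random choice from what remains.
\end{definition}

Minimum bisection, minimum $k$-section and the maximum a posteriori
labelling are of type (i). Modularity with any resolution parameter and
at most $L$ classes is of type (ii).

\begin{theorem}\label{thm:fail}
For every $k\ge2$ and $\theta\in(0,1)$ there is $\eta>0$ such that, for
every $d<d_*(k,\theta)+\eta$ and every cut criterion, $\hat\sigma$ is
uninformative. The same $\eta$ can be used for all $\theta$ in a compact
subset of $(0,1)$.
\end{theorem}

\begin{remark}
For $k=2$, Theorem~\ref{thm:fail} gives a minimum bisection with
$\langle\hat\sigma,\tau\rangle/n\to0$ in probability. In the window
$d_*<d<d_*+\eta$, polynomial-time algorithms therefore succeed, while
exact maximum likelihood fails. For larger $k$, the theorem does not
require the value of $d_*$.
\end{remark}

\begin{remark}
The theorem has two limitations. Our $\eta$ is very small, and we do not
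locate the threshold of $\hat\sigma$. Also, the proof uses the
tie-breaking rule above, and it does not cover a uniformly random
optimizer.
\end{remark}

From now on $n$ is even whenever we speak of bisections. For
$\beta<\infty$, the \emph{balanced Ising model} gives a bisection
$\sigma\in\{\pm1\}^n$ probability proportional to
$\exp(\beta d^{-1/2}\sum_{uv\in E}\sigma_u\sigma_v)$.

\begin{theorem}\label{thm:succeed}
Let $k=2$, $\lambda>1$ and $\beta\in(1,\infty]$. There are $\eps>0$ and
$d_0$ with the following property. Suppose that $d_0\le d\le n/d_0$ and
$d\theta^2\ge\lambda^2$, where $d$ and $\theta$ may depend on $n$. If
$\beta=\infty$, then a.a.s.\ every minimum bisection $\sigma$ satisfies
\[
|\langle\sigma,\tau\rangle|\ge\eps n.
\]
If $\beta<\infty$, then a sample from the balanced Ising model satisfies
this a.a.s.
\end{theorem}

\begin{corollary}
For $k=2$ and $d>1$, let $t(d)$ be the infimum of the $t$ such that,
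whenever $d\theta^2>t$, a.a.s.\ every minimum bisection has
$|\langle\sigma,\tau\rangle|=\Omega(n)$. Then $t(d)>1$ for every $d>1$,
and $t(d)\to1$ as $d\to\infty$.
\end{corollary}

Theorem~\ref{thm:succeed} comes from a statement about the SK model. For
a function $f$ on a subset of $\{\pm1\}^n$, write
\[
M_\beta(f)=\frac1{\beta n}\log\sum_\sigma e^{\beta f(\sigma)},
\qquad M_\infty(f)=\frac1n\max_\sigma f(\sigma).
\]
Let $H_n(\sigma)=n^{-1/2}\sum_{u<v}\xi_{uv}\sigma_u\sigma_v$, where the
$\xi_{uv}$ are independent standard Gaussians. Let $F_\beta(h)$ be the
limit of $\E M_\beta(H_n+h\sum_u\sigma_u)$, taken over the whole cube.

\begin{theorem}\label{thm:sk}
For every $\beta\in(1,\infty]$,
\[
F_\beta(h)=F_\beta(0)+\frac{h^2}2+o(h^2)\qquad\text{as }h\to0.
\]
\end{theorem}

This is Toulouse's prediction. Its proof shows that the support of the
Parisi measure accumulates at $0$. Auffinger, Chen and Zeng~\cite{ACZ}
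proved that the support is infinite when $\beta=\infty$, and
Zhou~\cite{Zhou} proved that it is an interval for $\beta$ slightly
above $1$. We recall that the absence of gaps at all temperatures has
since been announced in preprints of Lopatto and of H.-B.~Chen. We have
not checked those preprints and do not use them. They would imply our
statement about the support, for which we claim only a short proof.

\subsection{Proof techniques}

\subsubsection{What a cut cannot see}
Suppose that two vertices are connected through two auxiliary vertices.
These can form a path of length three, or a path of length two with a
leaf on its middle vertex. The two forms transmit correlations
$\theta^3$ and $\theta^2$, so a Bayesian observer gains by telling them
apart. A cut criterion treats them identically unless it separates the
auxiliary vertices, and an exchange argument shows that it almost never
does. Thus $\hat\sigma$ is essentially a function of a graph in which
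the two forms have been confused. Moitra, Perry and Wein~\cite{MPW}
used vertices of degree two in a related way, to show that a monotone
adversary can move the threshold.

\subsubsection{Moving an unknown threshold}
Confusing the two forms loses information, while raising $d$ adds
information. We show that the loss is at least a constant times the mean
squared posterior correlation, and that the gain is at most a constant
times the same quantity. The loss therefore outweighs a small increase
in $d$. This is the scheme of Aizenman and Grimmett~\cite{AG} for strict
inequalities in percolation, applied to a relative entropy. Expressing
such derivatives through two posterior samples is standard; see, for
example,~\cite{CKPZ}. Theorem~\ref{thm:fail} is proved in
Section~\ref{sec:fail}.

\subsubsection{The first gap of the Parisi measure}
The passage from large degree to the SK model follows~\cite{DMS,Sen},
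and the reduction of a ferromagnetic term to an external field
follows~\cite{Chen}. The main step is to exclude a gap $(0,q)$ in the
support of the Parisi measure. We reduce this to an inequality for a
tilted Gaussian on the line, and prove the inequality by expanding the
square root of its density in Hermite polynomials. This is done in
Section~\ref{sec:succeed}.

\section{Failure at bounded degree}\label{sec:fail}

Fix $k$ and a compact range of $\theta$. Choose $0<d_-<d_+$ so that
$d_*$ stays in a compact subset of $(d_-,d_+)$. Choose
$\delta\in(0,1/2)$ with
\begin{equation}\label{eq:delta}
\delta d_+\exp(1+4k^2d_+)<1.
\end{equation}
Let $S$ consist of the first $\lfloor\delta n\rfloor$ vertices, let
$U=V\setminus S$, and let $N=|U|$. For an observation $Y$, put
\[
\cQ(Y)=\frac1{N^2}\sum_{u,v\in U}
\E\Big[\E[\kappa(\tau_u,\tau_v)\mid Y]^2\Big].
\]
By Jensen's inequality, $\cQ$ increases when more is observed.

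Let $G^+$ be the multigraph in which $u$ and $v$ are joined by a Poisson
number of edges, with mean $\frac dn(1+\theta\kappa(\tau_u,\tau_v))$.
Jointly with $\tau$, its underlying simple graph is within $o(1)$ of $G$
in total variation, since the squared Hellinger distance is $O(n^{-3})$
for each pair. We may therefore take $G$ to be that simple graph.

A \emph{piece} is a component of the graph induced on $S$, together with
its edges to $U$. We call these edges its \emph{legs}. A
\emph{connector} is a piece with two vertices, one inner edge and
exactly two legs, such that the inner edge has weight above $1/2$ and
both legs have weight below $1/2$. A connector is \emph{long} if each of
its vertices carries one leg, and \emph{short} if one vertex carries
both. The \emph{blinded graph} $\tilde G$ records all of $G$ and its
weights, except that in each connector it does not say to which of the
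two vertices a leg is attached.

The main result of this section is that blinding raises the threshold.

\begin{proposition}\label{prop:blind}
There is $\eta>0$ such that if $|d-d_*|<\eta$, then
$\cQ(\tilde G,W)\to0$ for every random variable $W$ with entropy $o(n)$.
\end{proposition}

We first deduce Theorem~\ref{thm:fail}. A partition \emph{splits} a
connector if it puts the two vertices in different classes.

\begin{lemma}\label{lem:split}
For every cut criterion, $\hat\sigma$ splits $O(1+\sqrt{|E|})$
connectors.
\end{lemma}

\begin{proof}
A \emph{move} takes one vertex of a split connector to the class of the
other. It removes the inner edge from the cut, and it can add only the
legs of the vertex that moved. Moves in different connectors affect
different edges. Suppose that $j\ge1$ moves in distinct connectors
preserve every $z_i$, and that the moved vertices carry at most $j$ legs
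in total. Then the cut does not grow, and its weight strictly decreases.
Hence $\hat\sigma$ admits no such set of moves.

Form a multigraph on the classes, with one edge for each split long
connector. If it had a cycle, we could move one vertex along each edge
of the cycle. All these vertices have degree two, so this would preserve
both sizes and volumes. The multigraph is therefore a forest. For
criteria (i) and (ii), it has fewer than $L$ edges.

Now consider split short connectors whose vertex of degree three is in
class $i$ and whose leaf is in class $i'$. Given two of them, we can move
the leaf in one and the other vertex in the other, which preserves
sizes. Given four, we can move three leaves and one vertex of degree
three, which preserves volumes. In both cases the moved vertices carry
two legs. So for (i) and (ii), at most $3L^2$ short connectors are
split.

For (iii), moving a leaf to the class of its neighbor lowers the cut by
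one and raises $\sum z_i^2$ by less than $4|E|$. So no short connector
is split. Suppose that a long connector is split between classes $i$ and
$i'$. Neither of its two moves enlarges the cut, so neither can lower
$\sum z_i^2$. This gives $|z_i-z_{i'}|\le2$. Merging the two classes is
not an improvement, which gives $z_iz_{i'}\ge2|E|$. Both classes thus
have volume at least $\sqrt{2|E|}-2$. There are $O(\sqrt{|E|})$ such
classes, and the split connectors form a forest on them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
For $d<d_*$ there is nothing to prove, so let $|d-d_*|<\eta$. Let $W$
list the connectors split by $\hat\sigma$, together with the way their
legs are attached. By Lemma~\ref{lem:split}, the entropy of $W$ is
$O(\sqrt n\log n)$.

Consider the partitions that split exactly the connectors listed in $W$.
For each of them, the size and weight of the cut and the sizes and
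volumes of the classes are determined by $(\tilde G,W)$. Given $\tau$,
$G$, the weights and $W$, the partition $\hat\sigma$ is uniform among
the best of these partitions. Hence $\hat\sigma$ is independent of
$\tau$ given $(\tilde G,W)$, and so
$\cQ(\hat\sigma)\le\cQ(\tilde G,W)\to0$. The law of
$(\tau,\hat\sigma)$ is invariant under permutations of $V$, so this
means that $\hat\sigma$ is uninformative.
\end{proof}

\subsection{Poisson observations}

In the rest of this section, $\tau$ denotes the labels of $U$ only.

A \emph{family} $f$ consists of an integer $m=m_f\ge0$ and a function
$\psi_f:[k]^m\to[0,k^m]$ whose average over any $m-1$ of its arguments
is $1$. For $m\le1$ we take $\psi_f=1$. To observe $f$ at rate $r$ is to
observe a Poisson process $Z_r$ on $U^m$ with intensity
$nrN^{-m}\psi_f(\tau_{\mathbf u})$ at $\mathbf u\in U^m$. Its
\emph{reference law} is the one obtained by replacing $\psi_f$ with $1$.

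Let $\phi(x)=x\log x-x+1$, and define
\[
J_f(Y)=\frac1{N^m}\sum_{\mathbf u\in U^m}
\E\,\phi\big(\E[\psi_f(\tau_{\mathbf u})\mid Y]\big).
\]
Suppose that $Y$ and the process are independent given $\tau$. Raising
the rate from $s$ to $s+ds$ adds a point at $\mathbf u$ with conditional
probability $nN^{-m}\E[\psi_f(\tau_{\mathbf u})\mid Y,Z_s]\,ds$. Under
the reference law, this probability is $nN^{-m}ds$. The chain rule for
relative entropy thus gives the usual formula for a counting process:
\begin{equation}\label{eq:chain}
\E\,\mathrm{KL}\big(\mathrm{law}(Z_r\mid Y)\,\big\|\,
\text{reference}\big)=n\int_0^rJ_f(Y,Z_s)\,ds .
\end{equation}
For $t\in[0,1]$, we write $J_t$ for the quantity attached to the
\emph{pair family}, which has $m=2$ and $\psi=1+t\kappa$.

\begin{lemma}\label{lem:J}
For every observation $Y$, every family $f$ and all $s,t\in[0,1]$,
\begin{gather}
0\le J_f\le(4k^2)^{m_f}\Big(\cQ+\frac{2k}N\Big),\label{eq:Jupper}\\
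\frac{t^2}{2k}\cQ\le J_t\le t^2\cQ,\qquad
\frac{J_s+J_t}2-J_{(s+t)/2}\ge\frac{(s-t)^2}{8k}\cQ.\label{eq:Jpair}
\end{gather}
\end{lemma}

\begin{proof}
We have $\phi(1)=\phi'(1)=0$, $0\le\phi(x)\le(x-1)^2$, and
$\phi''\ge1/k$ on $(0,k]$. These facts give~\eqref{eq:Jpair}.

For~\eqref{eq:Jupper}, draw two independent samples from the law of
$\tau$ given $Y$. Let $R$ be their joint empirical distribution on
$[k]^2$. Since $\phi(x)\le(x-1)^2$, we have $J_f\le\E P(R)$, where
\[
P(R)=\sum_{\mathbf j,\mathbf j'\in[k]^m}
(\psi_f(\mathbf j)-1)(\psi_f(\mathbf j')-1)\prod_{i=1}^mR(j_i,j'_i).
\]
Let $R_0$ be uniform on $[k]^2$, and let $\Delta=R-R_0$. By the
averaging property of $\psi_f$, the function $t\mapsto P(R_0+t\Delta)$
and its derivative vanish at $0$. On $[0,1]$, its second derivative is
at most $m^2k^{2m}\|\Delta\|_1^2$. Therefore
$P(R)\le(4k^2)^mk^2\|\Delta\|_2^2$.

Let $R_1$ and $R_2$ be the marginals of $R$. Expanding $\kappa$ gives
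\begin{equation}\label{eq:Qreplica}
\cQ=\E\big[k^2\|R\|_2^2-k\|R_1\|_2^2-k\|R_2\|_2^2+1\big].
\end{equation}
Each sample has the same unconditional law as $\tau$, so
$\E\,k\|R_i\|_2^2=1+(k-1)/N$. Since
$k^2\|\Delta\|_2^2=k^2\|R\|_2^2-1$, we conclude that
$\E\,k^2\|\Delta\|_2^2=\cQ+2(k-1)/N$.
\end{proof}

The bracket in~\eqref{eq:Qreplica} is nonnegative. Indeed, it is $k^2$
times the squared norm of $R$ after its rows and columns have been
centered.

A \emph{probe} is an observation $Z$ of the pair family with
$t=\theta$, at a fixed rate $\eps>0$, independent of everything else
given $\tau$. Let $D_\eps(Y)$ be the left side of~\eqref{eq:chain} for
the probe. By~\eqref{eq:chain}, \eqref{eq:Jpair} and the monotonicity of
$\cQ$,
\begin{equation}\label{eq:probe}
\frac{\eps\theta^2}{2k}\,n\,\cQ(Y)\le D_\eps(Y)\le\eps n\,\cQ(Y,Z).
\end{equation}

\begin{lemma}\label{lem:side}
If $D_\eps(Y)=o(n)$ and $I(\tau;Y'\mid Y)=o(n)$, then $\cQ(Y')\to0$.
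\end{lemma}

\begin{proof}
We have $D_\eps(Y,Y')=D_\eps(Y)+I(Z;Y'\mid Y)$. By data processing, the
last term is at most $I(\tau;Y'\mid Y)$. Now apply the lower bound
in~\eqref{eq:probe} to $(Y,Y')$.
\end{proof}

\subsection{Coupling the graph to Poisson observations}

The \emph{shape} of a piece is its isomorphism class, with the legs left
dangling. Let $T$ be a shape that is a tree with $s$ vertices and $m$
legs, and fix a numbering of its legs. Give the ends of the legs the
labels $\mathbf j\in[k]^m$. Let $\psi_T(\mathbf j)$ be the average, over
labellings of the $s$ vertices, of the product of $1+\theta\kappa$ over
all edges and legs. Summing out leaves one at a time shows that $\psi_T$
defines a family. We give it the rate
\[
r_T(d)=\frac{\delta^s(1-\delta)^md^{\,s-1+m}e^{-ds}}{|\Aut T|},
\]
where automorphisms may also permute the legs at a vertex.

The shapes of long and short connectors both have two automorphisms, so
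they have the same rate. From each of them we split off one eighth of
the rate, which is the probability of the condition on the weights. This
gives two connector families, each of rate $\rho(d)/2$, where
\[
\rho(d)=\tfrac18\delta^2(1-\delta)^2d^3e^{-2d}.
\]
They are the pair families with $t=\theta^3$ and $t=\theta^2$. Finally,
we represent the edges inside $U$ by the pair family with $t=\theta$, at
rate $(1-\delta)^2d/2$.

Let $Y_d$ be the observation of all these families at their rates
$r_f(d)$, independently given $\tau$. Let $\tilde Y_d$ be obtained by
superposing the two connector processes. The superposition is the pair
family with $t=\bar\theta:=(\theta^2+\theta^3)/2$, at rate $\rho(d)$.
Cayley's formula and~\eqref{eq:delta} give
\begin{equation}\label{eq:sum}
\sum_T(4k^2)^{m_T}\sup_{d\le d_+}r_T(d)
\le\sum_{s\ge1}\frac{s^{s-2}}{s!}\,\delta^sd_+^{\,s-1}e^{4k^2d_+s}
<\infty .
\end{equation}

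\begin{lemma}\label{lem:couple}
For $d\le d_+$, there is a coupling with common labels $\tau$ in which
$I(\tau;Y_d\mid G^+)=o(n)$ and $I(\tau;\tilde G\mid\tilde Y_d)=o(n)$.
\end{lemma}

\begin{proof}
Give the edges of $G^+$ independent weights, and let each edge of $G$
inherit the weight of a random one of its copies. Assign each tree piece
of $G^+$ to its family. Number its legs by a uniformly random
isomorphism with its shape. Let $n_{f,\mathbf j}$ count the pieces in
family $f$ whose legs end at the labels $\mathbf j$. The usual first and
second moment count of tree components gives
\[
n_{f,\mathbf j}/n\to r_f(d)k^{-m_f}\psi_f(\mathbf j)
\quad\text{in probability}.
\]
The corresponding counts $n'_{f,\mathbf j}$ in $Y_d$ have the same
limits. Since $\delta d<1$, the graph on $S$ is subcritical. Hence large
pieces hold a vanishing fraction of the vertices and legs, and pieces
with cycles have bounded expected total size. Writing $s_f$ for the
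number of vertices in the shape of $f$, we obtain
\begin{equation}\label{eq:counts}
\E\sum_{f,\mathbf j}(s_f+m_f)|n_{f,\mathbf j}-n'_{f,\mathbf j}|=o(n).
\end{equation}

Given $\tau$ and the counts, the ends of the legs are, in both models,
independent and uniform in the prescribed label classes. For each
$(f,\mathbf j)$, use the same ends for
$\min\{n_{f,\mathbf j},n'_{f,\mathbf j}\}$ of the pieces. The edges
inside $U$ can be coupled with a bounded expected number of
discrepancies.

To pass from one list of pieces to the other, it is enough to supply the
following data.
\begin{itemize}
\item The pieces to be deleted, and the families and label vectors of
the pieces to be added. By~\eqref{eq:counts}, these have entropy $o(n)$.
\item The ends of the added legs. Outside an event of exponentially
small probability, every label class has at least $N/2k$ vertices. Each
end then carries at most $\log(2k)$ further information about $\tau$,
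for a total of $o(n)$.
\item The pieces with cycles, the pieces changed by merging parallel
edges, and the discrepancies inside $U$. These have entropy
$O(\log n)$.
\end{itemize}
The weights, the numberings of the legs and the names of the vertices in
$S$ can then be generated without knowing $\tau$. The same data convert
$\tilde Y_d$ into the blinded list, so both claims follow.
\end{proof}

\subsection{The cost of blinding}

For a vector of rates $r=(r_f)$, let $K(r)$ be the relative entropy of
the resulting observation with respect to its reference law. We also
write $K(Y)$ if $Y$ is that observation. By~\eqref{eq:chain},
\begin{equation}\label{eq:deriv}
\frac{\partial K}{\partial r_f}=nJ_f(Y).
\end{equation}
By~\eqref{eq:Jupper} and~\eqref{eq:sum}, these derivatives may be summed
along each of the line segments used below.

\begin{lemma}\label{lem:compare}
There are $\eta,\eps>0$ such that, for all $d',d\in[d_-,d_+]$ with
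$|d-d'|\le2\eta$,
\[
K(\tilde Y_d)+D_\eps(\tilde Y_d)\le K(Y_{d'})+O(1).
\]
\end{lemma}

\begin{proof}
The left side equals $K(\tilde Y_d,Z)$, where $Z$ is a probe. Move the
rates linearly from those of $Y_{d'}$ to those of $(\tilde Y_d,Z)$.
By~\eqref{eq:deriv}, the derivative of $K/n$ along this segment is
\[
-\rho(d')\Big(\frac{J_{\theta^2}+J_{\theta^3}}2-J_{\bar\theta}\Big)
+\big(\rho(d)-\rho(d')\big)J_{\bar\theta}
+\sum_f\big(r_f(d)-r_f(d')\big)J_f+\eps J_\theta,
\]
where the sum omits the connector families. By Lemma~\ref{lem:J}, this
is at most
\[
\Big(-\rho(d')\frac{(\theta^2-\theta^3)^2}{8k}
+\sum_f(4k^2)^{m_f}|r_f(d)-r_f(d')|+\eps\Big)\cQ+O(1/n),
\]
where the sum now includes them. The first term in the bracket is
negative and bounded away from zero. By~\eqref{eq:sum}, the second tends
to zero with $|d-d'|$, uniformly, and it does not involve $\theta$. The
bracket is therefore negative for small $\eta$ and $\eps$. Integrating
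along the segment proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blind}]
Take $\eta$ and $\eps$ from Lemma~\ref{lem:compare}, with $\eta$ so
small that $d_*\pm\eta\in[d_-,d_+]$. Put $d'=d_*-\eta$ and
$d''=d_*-\eta/2$.

At degree $d''$ we have $\cQ(G)\to0$. Revealing the edge multiplicities
changes the posterior probability of any labelling by at most a factor
\[
\exp\big(C(|E(G^+)|-|E(G)|)+C|E(G)|/n\big),
\]
which is bounded in probability. Since the bracket
in~\eqref{eq:Qreplica} is nonnegative and bounded, $\cQ(G^+)\to0$ at
degree $d''$.

By thinning this multigraph, we can produce both $G^+$ at degree $d'$
and a probe of some fixed rate $\eps'>0$. By~\eqref{eq:probe}, then,
$D_{\eps'}(G^+)=o(n)$ at degree $d'$. Lemmas~\ref{lem:side}
and~\ref{lem:couple} give $\cQ(Y_{d'})\to0$. Now raise all the rates
linearly from zero to those of $Y_{d'}$. Along the way $\cQ$ is at most
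$\cQ(Y_{d'})$, so~\eqref{eq:Jupper}, \eqref{eq:sum}
and~\eqref{eq:deriv} show that $K(Y_{d'})=o(n)$.

If $|d-d_*|<\eta$, then Lemma~\ref{lem:compare} gives
$D_\eps(\tilde Y_d)=o(n)$. By Lemma~\ref{lem:couple} and the assumption
on $W$, we also have $I(\tau;\tilde G,W\mid\tilde Y_d)=o(n)$. A second
application of Lemma~\ref{lem:side} completes the proof.
\end{proof}

\section{Success at large degree}\label{sec:succeed}

This section proves Theorems~\ref{thm:succeed} and~\ref{thm:sk}. We
begin by deducing the first from the second.

\begin{proof}[Proof of Theorem~\ref{thm:succeed}]
Condition on a labelling with $|\sum_u\tau_u|\le n^{2/3}$. Let $A$ be
the adjacency matrix, and put $\lambda'=\theta\sqrt d\ge\lambda$ and
$m(\sigma)=\langle\sigma,\tau\rangle/n$. On bisections,
$d^{-1/2}\sum_{uv\in E}\sigma_u\sigma_v$ differs by a constant from
\[
f(\sigma)=W(\sigma)+\frac{\lambda'}2\,n\,m(\sigma)^2,
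\qquad
W(\sigma)=\sum_{u<v}\frac{A_{uv}-\E A_{uv}}{\sqrt d}\,\sigma_u\sigma_v.
\]
Let $M^{\rm all}$ be $M_\beta(f)$ taken over all bisections, and let
$M^{\rm bad}$ be the same quantity over bisections with $|m|\le\eps$. It
suffices to show that $M^{\rm all}-M^{\rm bad}$ is a.a.s.\ bounded below
by a positive constant.

Suppose first that $\lambda'\ge20$. Bernstein's inequality and a union
bound give $\max|W|\le2n$ a.a.s. Some bisection has $m=1-o(1)$, so
$M^{\rm all}\ge(\frac12-o(1))\lambda'-2$. For $\eps\le1/2$ we have
$M^{\rm bad}\le\lambda'/8+2+\log2$, and we are done.

Now let $\lambda'\le20$. The coefficients of $W$ are independent and
centered. Their variances are $n^{-1}(1+O(d^{-1/2}+d/n))$, and their
third absolute moments are $O(n^{-1}d^{-1/2})$. For finite $b$, the
second and third derivatives of $M_b$ in any one coefficient are
$O(b/n)$ and $O(b^2/n)$. Replace the coefficients one at a time by those
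of $H_n$, as in Lindeberg's method. Over any subset of the cube, this
changes $\E M_b$ by
\[
O\big(b(d^{-1/2}+d/n)+b^2d^{-1/2}\big).
\]
Also $|M_b-M_\infty|\le(\log2)/b$, and $M_\beta$ has variance $O(1/n)$
by the Efron--Stein inequality. We may thus replace $W$ by $H_n$, with
an error that tends to zero as $d_0\to\infty$.

After this replacement, $M^{\rm bad}\le F_\beta(0)+10\eps^2+o(1)$. For
the other quantity, we use
\[
\frac{\lambda'm^2}2\ge hm-\frac{h^2}{2\lambda}.
\]
The substitution $s_u=\sigma_u\tau_u$ turns $H_n+hnm$ into the SK model
with uniform field $h$. A Gibbs sample $s$ from that model (a maximizer,
if $\beta=\infty$) has exchangeable coordinates, so
$\sum_u\sigma_u=\sum_us_u\tau_u=o(n)$ in probability. Such a $\sigma$
can be balanced by $o(n)$ flips. The flips change $H_n+hnm$ by $o(n)$,
because the matrix $(\xi_{uv}/\sqrt n)$ has bounded norm a.a.s.
Moreover, each bisection arises in this way from $e^{o(n)}$
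configurations. Hence
\[
M^{\rm all}\ge F_\beta(h)-\frac{h^2}{2\lambda}-o(1).
\]
Since $\lambda>1$, Theorem~\ref{thm:sk} provides an $h$ with
$F_\beta(h)-h^2/2\lambda>F_\beta(0)$. Now choose $\eps$ small and $d_0$
large.
\end{proof}

\subsection{An inequality for tilted Gaussians}

\begin{lemma}\label{lem:tilt}
Let $Z$ have density $e^\ell$ with respect to the standard Gaussian
measure, where $\ell$ is smooth, even, convex and not constant. Suppose
that $g=\ell'$ is concave on $[0,\infty)$, and that $g$ and $g'$ are
bounded. If
\[
\E Z^4\le3(\E Z^2)^2\qquad\text{and}\qquad\E g'(Z)^2\le\E g(Z)^2,
\]
then
\[
\E g'(Z)+\E g(Z)^2>\sqrt{\E g(Z)^2}.
\]
\end{lemma}

\begin{proof}
Write $\alpha=\E g'$, $y=\sqrt{\E g^2}>0$ and $\chi=(\alpha+y^2)/y$.
Suppose for a contradiction that $\chi\le1$. Then
$0\le\alpha\le y-y^2$, and so $y\le1$.

\emph{Two moment bounds.} As $|Z|$ grows, $g'$ decreases and $g^2$
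increases. Hence $\E g'g^2\le\alpha y^2$. Next, choose $c$ with
$c^2\E Z^2=y^2$. The variable $g^2-c^2Z^2$ has mean zero, and by
concavity it is first nonnegative and then nonpositive as $|Z|$ grows.
Since $g^2+c^2Z^2$ increases with $|Z|$, the product of the two has
nonpositive mean. Thus $\E g^4\le c^4\E Z^4\le3y^4$. Together with
$\E g'^2\le y^2$, these bounds give
\begin{equation}\label{eq:moments}
\E\big(g'+\tfrac12g^2\big)^2\le y^2\big(1+\alpha+\tfrac34y^2\big)
\le y^2\big(1+y-\tfrac14y^2\big).
\end{equation}

\emph{The Hermite expansion.} Let $u=e^{\ell/2}$, so that
\[
u'=\tfrac12gu,\qquad u''=\tfrac12\big(g'+\tfrac12g^2\big)u\ge0.
\]
In Gaussian $L^2$, write $u=\sum_jc_je_j$, where $e_j$ is the normalized
Hermite polynomial of degree $j$. Only even $j$ occur, and
$e_j'=\sqrt j\,e_{j-1}$. For $j\ge2$, put $z_j=2\sqrt j\,c_j/y$. From
$4\|u'\|^2=y^2$ and~\eqref{eq:moments}, we get
\begin{equation}\label{eq:zsum}
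\sum_{j\ge2}z_j^2=1,\qquad\sum_{j\ge2}(j-2)z_j^2\le y-\frac{y^2}4.
\end{equation}
The identity $\alpha+y^2=2\langle u'',u\rangle+y^2/2$ becomes
\begin{equation}\label{eq:chi}
\chi=c_0z_2+\frac y2(1+X),\qquad
X=\sum_{j\ge2}\sqrt{\frac{j+1}j}\,z_jz_{j+2}.
\end{equation}
Since $u''\ge0$, both $\langle u'',1\rangle$ and
$\langle u'',x^2\rangle$ are nonnegative. These two inequalities say
that
\begin{equation}\label{eq:z4}
z_2\ge0,\qquad z_4\ge-z_2/\sqrt6.
\end{equation}
Define
\[
B=\sum_{j\ge6}\Big(\frac j2-2\Big)z_j^2,\qquad
c_*=\sqrt{1-\frac{y^2}8},\qquad
z_*=\sqrt{1-\frac y2+\frac{y^2}8}.
\]
As $\|u\|=1$ and $c_0>0$, we have $c_0\ge c_*$. By~\eqref{eq:zsum},
$z_2^2\ge z_*^2+B\ge5/8$. In particular,
$z_2\ge z_*+B/(1+z_*)$. For $y\le1$ we have
$1+z_*\le2-3y/16\le2c_*$, and therefore
\begin{equation}\label{eq:main-term}
c_0z_2\ge c_*z_*+B/2.
\end{equation}

\emph{The cross terms.} We claim that
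\begin{equation}\label{eq:cross}
-X\le\frac7{15}+B.
\end{equation}
If $z_4\ge0$, then the first two terms of $X$ have a nonnegative sum,
because $z_2\ge|z_6|$. If $z_4<0$, then~\eqref{eq:z4} gives
$z_4^2\le1/7$ and
$\sqrt{3/2}\,z_2|z_4|\le\frac37(z_2^2+z_4^2)$. In both cases,
\[
-X\le\frac37\Big(1-\sum_{j\ge6}z_j^2\Big)+\sqrt{\frac5{28}}\,|z_6|
+\sqrt{\frac76}\sum_{j\ge6}|z_jz_{j+2}|.
\]
By the inequality of arithmetic and geometric means,
\begin{gather*}
\sqrt{\tfrac5{28}}\,|z_6|\le\tfrac4{105}+\tfrac{75}{64}z_6^2,\qquad
\sqrt{\tfrac76}\,|z_6z_8|\le\tfrac14z_6^2+\tfrac76z_8^2,\\
\sqrt{\tfrac76}\sum_{j\ge8}|z_jz_{j+2}|\le\tfrac76\sum_{j\ge8}z_j^2.
\end{gather*}
The resulting constant term is $\frac37+\frac4{105}=\frac7{15}$. The
coefficient of $z_6^2$ is $\frac{91}{64}-\frac37<1$, that of $z_8^2$ is
$\frac73-\frac37<2$, and each later coefficient is
$\frac76-\frac37<1$. This proves~\eqref{eq:cross}.

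\emph{Conclusion.} Combining~\eqref{eq:chi}, \eqref{eq:main-term}
and~\eqref{eq:cross}, and using $y\le1$, we obtain
$\chi\ge c_*z_*+4y/15$. On the other hand,
\[
(c_*z_*)^2-\Big(1-\frac{4y}{15}\Big)^2
\ge y\Big(\frac1{30}-\frac{16y}{225}+\frac{3y^2}{64}\Big)>0,
\]
since the quadratic has discriminant $(16/225)^2-1/160<0$. Hence
$\chi>1$, a contradiction.
\end{proof}

\subsection{The Parisi formula}

Let $\gamma:[0,1)\to[0,\beta]$ be nondecreasing, right-continuous and
integrable. Its \emph{support} means the support in $[0,1)$ of the
measure $d\gamma$, with the convention $\gamma(0-)=0$. Let
$\Phi=\Phi^\gamma$ solve
\begin{equation}\label{eq:pde}
\Phi_t+\tfrac12\big(\Phi_{xx}+\gamma(t)\Phi_x^2\big)=0,\qquad
\Phi(1,x)=\beta^{-1}\log(2\cosh\beta x).
\end{equation}
For $\beta=\infty$, the terminal value is $|x|$. The function $\Phi$ is
even and convex in $x$, and $|\Phi_x|\le1$. Its $x$-derivatives of every
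positive order are continuous, and bounded for $t$ bounded away from
$1$. The map $\gamma\mapsto\Phi^\gamma$ is Lipschitz from $L^1$ to
$L^\infty$. For these standard facts, see~\cite{AC15,AC17,CHL}. Put
\[
\cP(\gamma,h)=\Phi^\gamma(0,h)-\frac12\int_0^1t\gamma(t)\,dt,
\]
and let $X$ solve $dX_t=\gamma(t)\Phi_x(t,X_t)\,dt+dB_t$ with $X_0=h$,
where $B$ is a Brownian motion. We use the following known results.

\begin{theorem}\label{thm:parisi}
Let $\beta\in(1,\infty]$.
\begin{enumerate}[(a)]
\item $F_\beta(h)=\min_\gamma\cP(\gamma,h)$~\cite{Tal,AC17}.
\item If $\gamma$ is a minimizer and $q$ is in its support, then
$\E\Phi_x(q,X_q)^2=q$ and
$\E\Phi_{xx}(q,X_q)^2\le1$~\cite{AC15,JT,CHL}.
\item If $\gamma$ is a minimizer for $h=0$, then its support meets
$(0,1)$~\cite{Ton,ACZ}.
\end{enumerate}
\end{theorem}

Write $\Gamma(t)=\E\Phi_x(t,X_t)^2$. It\^o's formula gives
\begin{equation}\label{eq:ito}
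\Gamma'(t)=\E\Phi_{xx}(t,X_t)^2,\qquad
\frac d{dt}\E\Phi_{xx}(t,X_t)=-\gamma(t)\Gamma'(t).
\end{equation}
We also need a familiar property of GHS type; compare~\cite{EMN}.

\begin{lemma}\label{lem:ghs}
For $t<1$, the function $\Phi_x(t,\cdot)$ is concave on $[0,\infty)$.
\end{lemma}

\begin{proof}
First let $\beta$ be finite and let $\gamma$ be a step function. Then
$w=\Phi_{xxx}$ is bounded, and it solves
\[
w_t+\tfrac12w_{xx}+\gamma\Phi_xw_x+3\gamma\Phi_{xx}w=0,
\]
a linear equation with bounded coefficients. We have $w(t,0)=0$, and
$w(1,x)\le0$ for $x\ge0$. The maximum principle gives $w\le0$ for
$x\ge0$. In general, $\Phi$ is a uniform limit of such solutions, and by
convexity their first derivatives converge as well.
\end{proof}

\begin{proposition}\label{prop:marginal}
Let $\gamma$ be a minimizer for $h=0$. Then its support accumulates at
$0$, and $\Phi_{xx}(0,0)=1$.
\end{proposition}

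\begin{proof}
Let $q$ be the infimum of the positive points of the support. By
Theorem~\ref{thm:parisi}(c), $q<1$. Suppose that $q>0$. Then $q$ is in
the support, and $\gamma$ equals a constant $\zeta$ on $[0,q)$. Put
$\psi=\Phi(q,\cdot)$.

If $\zeta=0$, then $X_q$ is a centered Gaussian of variance $q$. By
Theorem~\ref{thm:parisi}(b) and the Gaussian Poincar\'e inequality,
\[
q=\E\psi'(X_q)^2\le q\,\E\psi''(X_q)^2\le q.
\]
Equality forces $\psi'$ to be linear. This is impossible, because
$\psi'$ is bounded, odd and not zero.

So $\zeta>0$. Then $0$ is in the support, and
Theorem~\ref{thm:parisi}(b) gives $\Phi_{xx}(0,0)\le1$. On $[0,q]$, the
function $e^{\zeta\Phi}$ solves the backward heat equation, and $X$ is
the associated Doob transform of Brownian motion. Hence
$Z=X_q/\sqrt q$ has density $e^\ell$ with respect to the standard
Gaussian measure, where
$\ell(x)=\zeta\psi(\sqrt q\,x)-\zeta\Phi(0,0)$. Moreover,
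\[
\log\E e^{sZ}=\frac{s^2}2+\zeta\Phi(0,\sqrt q\,s)-\zeta\Phi(0,0).
\]
The fourth cumulant of $Z$ is thus $\zeta q^2\Phi_{xxxx}(0,0)$, which is
nonpositive by Lemma~\ref{lem:ghs}. By the same lemma, $g=\ell'$ is
concave on $[0,\infty)$. Finally, Theorem~\ref{thm:parisi}(b) gives
$\E g^2=\zeta^2q^2$ and $\E g'^2\le\zeta^2q^2$. So
Lemma~\ref{lem:tilt} applies, and by~\eqref{eq:ito},
\[
\Phi_{xx}(0,0)=\E\psi''(X_q)+\zeta\,\E\psi'(X_q)^2
=\frac{\E g'+\E g^2}{\zeta q}>1.
\]
This is a contradiction, so $q=0$.

There are therefore points $q_i\downarrow0$ with $\Gamma(q_i)=q_i$.
Since $\Gamma(0)=0$, we get $\Phi_{xx}(0,0)^2=\Gamma'(0)=1$.
\end{proof}

It remains to compare a small field with no field.

\begin{lemma}\label{lem:limit}
Let $h_i\to0$, and let $\gamma_i$ be a minimizer for $h_i$. There is a
minimizer $\gamma$ for $h=0$ such that, along a subsequence,
\[
\Phi^{\gamma_i}(0,x)-\Phi^{\gamma_i}(0,0)
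\to\Phi^\gamma(0,x)-\Phi^\gamma(0,0)\quad\text{for every }x.
\]
\end{lemma}

\begin{proof}
We have $\cP(\gamma_i,0)\le\cP(\gamma_i,h_i)\to F_\beta(0)$. For finite
$\beta$, a subsequence of the $\gamma_i$ converges in $L^1$, and the
lemma follows.

For $\beta=\infty$, put
$\bar\Phi^\gamma(t,x)=\Phi^\gamma(t,x)-\frac12\int_t^1\gamma$. Then
\[
\bar\Phi_t+\tfrac12\bar\Phi_{xx}=\tfrac12\gamma(1-\bar\Phi_x^2),
\qquad
\cP(\gamma,h)=\bar\Phi^\gamma(0,h)+\frac12\int_0^1(1-t)\gamma(t)\,dt.
\]
Comparison with $\pm x$ and with the heat equation gives
$|x|\le\bar\Phi(t,x)\le|x|+\sqrt{1-t}$. By comparison again, for every
$s<1$,
\begin{equation}\label{eq:compare}
|\bar\Phi^\gamma(0,x)-\bar\Phi^{\gamma'}(0,x)|
\le\sqrt{1-s}+\frac12\int_0^s|\gamma-\gamma'|.
\end{equation}
The integrals $\int(1-t)\gamma_i$ are bounded, so
$\gamma_i(t)\le C/(1-t)^2$. By Helly's theorem, a subsequence converges
in $L^1[0,s]$, for every $s<1$, to a nondecreasing right-continuous
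function $\gamma$.

We check that $\gamma$ is integrable. Let $q$ be in the support of
$\gamma_i$, and let $q_0$ be the least point of that support. With
$\Gamma$, $\Phi$ and $X$ defined from $(\gamma_i,h_i)$,
Theorem~\ref{thm:parisi}(b) and~\eqref{eq:ito} give
\[
\int_0^q\gamma_i=\int_{[0,q]}\big(\Gamma(q)-\Gamma(s)\big)\,d\gamma_i(s)
=\int_{q_0}^q\gamma_i\Gamma'\le\E\Phi_{xx}(q_0,X_{q_0})\le1.
\]
Each point in the support of $\gamma$ is a limit of such points $q$. If
that support accumulates at $1$, it follows that $\int_0^1\gamma\le1$.
Otherwise $\gamma$ is bounded.

By~\eqref{eq:compare},
$\bar\Phi^{\gamma_i}(0,\cdot)\to\bar\Phi^\gamma(0,\cdot)$. By Fatou's
lemma, $\cP(\gamma,0)\le F_\infty(0)$, so $\gamma$ is a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sk}]
If $\gamma$ is a minimizer for $h=0$, then
Proposition~\ref{prop:marginal} gives
\[
F_\beta(h)-F_\beta(0)\le\Phi^\gamma(0,h)-\Phi^\gamma(0,0)
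=\frac{h^2}2+o(h^2).
\]
For the lower bound, take $h_i\downarrow0$ and pass to the subsequence
given by Lemma~\ref{lem:limit}. Fix $x>0$. Since
$F_\beta(0)\le\cP(\gamma_i,0)$, Lemma~\ref{lem:ghs} shows that, once
$h_i\le x$,
\[
\frac{F_\beta(h_i)-F_\beta(0)}{h_i^2}
\ge\frac{\Phi^{\gamma_i}(0,h_i)-\Phi^{\gamma_i}(0,0)}{h_i^2}
\ge\frac{\Phi^{\gamma_i}(0,x)-\Phi^{\gamma_i}(0,0)}{x^2}.
\]
Let $i\to\infty$, and then let $x\to0$. By
Proposition~\ref{prop:marginal}, the right side tends to $1/2$. Since
$F_\beta$ is even, this completes the proof.
\end{proof}

\section{A conjecture for regular models}

Theorem~\ref{thm:fail} relies on the irregularity of $G$. Mossel, Neeman
and Sly~\cite{MNS15} also proposed a $d$-regular model, in which the
labels at the ends of an edge have correlation $\theta$. Its predicted
threshold is $(d-1)\theta^2=1$, and it has no connectors.

\begin{conjecture}
For all sufficiently large fixed $d$, every minimum bisection of the
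regular model is a.a.s.\ correlated with the planted partition whenever
$(d-1)\theta^2>1$.
\end{conjecture}

Our only evidence is heuristic. The analogue of
Proposition~\ref{prop:marginal} on the regular tree would say that, in
the absence of planting, ground state correlations decay like
$(d-1)^{-r/2}$ at distance $r$. The linear response to the planted
labels would then be $\sum_r(d-1)^{r/2}\theta^r$, which begins to
diverge exactly at the threshold. Castellani, Krzakala and
Ricci-Tersenghi~\cite{CKR} discuss the corresponding prediction for spin
glasses with biased couplings.

\section{Open problems}

The most immediate question is whether Theorem~\ref{thm:fail} holds when
ties are broken uniformly. The number of optimal ways to cut a path
depends on its length, so a uniform optimizer is not blind to the form
of a connector. The same difficulty arises at positive temperature.

\begin{conjecture}
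Let $k=2$ and fix $d>1$.
\begin{enumerate}
\item A uniformly random minimum bisection is uninformative for all
$\theta$ sufficiently close to $d^{-1/2}$.
\item The same holds for the balanced Ising model at every temperature
except the one with $\tanh(\beta/\sqrt d)=d^{-1/2}$.
\end{enumerate}
\end{conjecture}

It would also be good to know the order of $t(d)-1$. Our lower bound is
exponentially small in $d$, because connectors are rare. We expect that
ordinary fluctuations of the degrees produce a gap of polynomial size.

Finally, Theorem~\ref{thm:succeed} uses the symmetry of the Ising model
in an essential way. For $k\ge3$, we do not know whether the minimum
$k$-section reaches the threshold even as $d\to\infty$.

\begin{thebibliography}{99}
\small
\bibitem{Abbe} E.~Abbe. Community detection and stochastic block models:
recent developments. \emph{J. Mach. Learn. Res.} 18, 2018.
\bibitem{AS} E.~Abbe and C.~Sandon. Proof of the achievability
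conjectures for the general stochastic block model. \emph{Comm. Pure
Appl. Math.} 71, 2018.
\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for
critical points in percolation and ferromagnetic models. \emph{J. Stat.
Phys.} 63, 1991.
\bibitem{AC15} A.~Auffinger and W.-K.~Chen. On properties of Parisi
measures. \emph{Probab. Theory Related Fields} 161, 2015.
\bibitem{AC17} A.~Auffinger and W.-K.~Chen. Parisi formula for the
ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45,
2017.
\bibitem{ACZ} A.~Auffinger, W.-K.~Chen and Q.~Zeng. The SK model is
infinite step replica symmetry breaking at zero temperature. \emph{Comm.
Pure Appl. Math.} 73, 2020.
\bibitem{BMNN} J.~Banks, C.~Moore, J.~Neeman and P.~Netrapalli.
Information-theoretic thresholds for community detection in sparse
networks. \emph{COLT}, 2016.
\bibitem{BC} P.~Bickel and A.~Chen. A nonparametric view of network
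models and Newman--Girvan and other modularities. \emph{PNAS} 106, 2009.
\bibitem{Bop} R.~Boppana. Eigenvalues and graph bisection: an
average-case analysis. \emph{FOCS}, 1987.
\bibitem{BCLS} T.~Bui, S.~Chaudhuri, F.~T.~Leighton and M.~Sipser. Graph
bisection algorithms with good average case behavior.
\emph{Combinatorica} 7, 1987.
\bibitem{CKR} T.~Castellani, F.~Krzakala and F.~Ricci-Tersenghi. Spin
glass models with ferromagnetically biased couplings on the Bethe
lattice. \emph{Eur. Phys. J. B} 47, 2005.
\bibitem{Chen} W.-K.~Chen. On the mixed even-spin
Sherrington--Kirkpatrick model with ferromagnetic interaction.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50, 2014.
\bibitem{CHL} W.-K.~Chen, M.~Handschy and G.~Lerman. On the energy
landscape of the mixed even $p$-spin model. \emph{Probab. Theory Related
Fields} 171, 2018.
\bibitem{CCKS} A.~Coja-Oghlan, O.~Cooley, M.~Kang and K.~Skubch. The
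minimum bisection in the planted bisection model. \emph{Theory Comput.}
13, 2017.
\bibitem{CKPZ} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins and
L.~Zdeborov\'a. Information-theoretic thresholds from the cavity method.
\emph{Adv. Math.} 333, 2018.
\bibitem{DKMZ} A.~Decelle, F.~Krzakala, C.~Moore and L.~Zdeborov\'a.
Asymptotic analysis of the stochastic block model for modular networks
and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.
\bibitem{DMS} A.~Dembo, A.~Montanari and S.~Sen. Extremal cuts of sparse
random graphs. \emph{Ann. Probab.} 45, 2017.
\bibitem{DF} M.~Dyer and A.~Frieze. The solution of some random NP-hard
problems in polynomial expected time. \emph{J. Algorithms} 10, 1989.
\bibitem{EMN} R.~Ellis, J.~Monroe and C.~Newman. The GHS and other
correlation inequalities for a class of even ferromagnets. \emph{Comm.
Math. Phys.} 46, 1976.
\bibitem{JT} A.~Jagannath and I.~Tobasco. Some properties of the phase
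diagram for mixed $p$-spin glasses. \emph{Probab. Theory Related Fields}
167, 2017.
\bibitem{JMR} A.~Javanmard, A.~Montanari and F.~Ricci-Tersenghi. Phase
transitions in semidefinite relaxations. \emph{PNAS} 113, 2016.
\bibitem{Mas} L.~Massouli\'e. Community detection thresholds and the
weak Ramanujan property. \emph{STOC}, 2014.
\bibitem{MPW} A.~Moitra, W.~Perry and A.~Wein. How robust are
reconstruction thresholds for community detection? \emph{STOC}, 2016.
\bibitem{MNS15} E.~Mossel, J.~Neeman and A.~Sly. Reconstruction and
estimation in the planted partition model. \emph{Probab. Theory Related
Fields} 162, 2015; arXiv preprint, 2012.
\bibitem{MNS18} E.~Mossel, J.~Neeman and A.~Sly. A proof of the block
model threshold conjecture. \emph{Combinatorica} 38, 2018.
\bibitem{MSS} E.~Mossel, A.~Sly and Y.~Sohn. Exact phase transitions for
stochastic block models and reconstruction on trees. \emph{STOC}, 2023.
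\bibitem{New} M.~Newman. Equivalence between modularity optimization and
maximum likelihood methods for community detection. \emph{Phys. Rev. E}
94, 2016.
\bibitem{NG} M.~Newman and M.~Girvan. Finding and evaluating community
structure in networks. \emph{Phys. Rev. E} 69, 2004.
\bibitem{OAI} OpenAI. The exact reconstruction threshold for the
three-state symmetric channel. Preprint, github.com/openai/math, 2026.
\bibitem{RL} J.~Reichardt and M.~Leone. (Un)detectable cluster structure
in sparse networks. \emph{Phys. Rev. Lett.} 101, 2008.
\bibitem{Sen} S.~Sen. Optimization on sparse random hypergraphs and spin
glasses. \emph{Random Structures Algorithms} 53, 2018.
\bibitem{Tal} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.}
163, 2006.
\bibitem{Ton} F.~Toninelli. About the Almeida--Thouless transition line
in the Sherrington--Kirkpatrick mean-field spin glass model.
\emph{Europhys. Lett.} 60, 2002.
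\bibitem{Tou} G.~Toulouse. On the mean field theory of mixed spin
glass--ferromagnetic phases. \emph{J. Physique Lett.} 41, 1980.
\bibitem{ZM} P.~Zhang and C.~Moore. Scalable detection of statistically
significant communities and hierarchies, using message passing for
modularity. \emph{PNAS} 111, 2014.
\bibitem{Zhou} Y.~Zhou. Existence of full replica symmetry breaking for
the Sherrington--Kirkpatrick model at low temperature. Preprint, 2025.
\end{thebibliography}

\end{document}
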